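\documentclass[a4paper]{amsart}

\usepackage{amsfonts, amssymb, amsthm, amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\St}{\mathbb{S}^2}
\newcommand{\m}{\boldsymbol{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\scp}[2]{\left\langle #1, #2 \right\rangle}
\newcommand{\loc}{{\rm loc}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}\nolimits}
\renewcommand{\div}{\mathop{\mathrm{div}}\nolimits}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{definition}{Definition}
\newtheorem*{notation}{Notation}

\title[Loss of uniqueness for Landau-Lifshitz-Gilbert]{Loss of uniqueness from smooth data for the Landau-Lifshitz-Gilbert equation in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
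For every $n\ge 3$ and every positive damping we construct smooth initial data for the Landau-Lifshitz-Gilbert equation whose solution becomes singular in finite time and then has arbitrarily many different continuations. All of them are smooth again at once and satisfy the energy identity. For $n=3$ they have a single singular point in space-time and pairwise different Hopf invariants. The proof rests on a scaling limit in which a $k$-th root of the shape parameter of a thin tube of harmonic spheres solves a linear complex heat equation, and on the ambiguity of this root once the tube has pinched.
\end{abstract}

\section*{Introduction and results}

A ferromagnetic spin field $\m:(0,T)\times\R^n\to\St$ driven by exchange interaction obeys the Landau-Lifshitz-Gilbert equation (LLG)
\begin{equation}\label{eq:LLG}
\del_t\m=-\m\times\Delta\m-\lambda\,\m\times(\m\times\Delta\m)
\end{equation}
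with a damping constant $\lambda>0$. Regular solutions dissipate the Dirichlet energy $E(\m)=\frac12\int_{\R^n}|\nabla\m|^2\,dx$ according to
\begin{equation}\label{eq:energy}
E(\m(t_2))+\frac{\lambda}{1+\lambda^2}\int_{t_1}^{t_2}\int_{\R^n}|\del_t\m|^2\,dx\,dt=E(\m(t_1)),
\end{equation}
and they satisfy the local energy law and the stationarity condition
\begin{equation}\label{eq:local}
\begin{split}
\tfrac12\,\del_t|\nabla\m|^2+\tfrac{\lambda}{1+\lambda^2}|\del_t\m|^2&=\div\scp{\del_t\m}{\nabla\m},\\
\div\left(\nabla\m\otimes\nabla\m-\tfrac12|\nabla\m|^2\,{\rm id}\right)&=\tfrac{1}{1+\lambda^2}\scp{\lambda\,\del_t\m+\m\times\del_t\m}{\nabla\m}.
\end{split}
\end{equation}

For $n\ge3$ the energy is supercritical. Melcher \cite{Melcher:12} proved that there is a unique global smooth solution if the initial gradient is small in $L^n$. Smallness in larger scaling invariant spaces also suffices, see \cite{Lin-Lai-Wang, Gutierrez-deLaire}. For large data there are global weak solutions \cite{Alouges-Soyeur}, with partial regularity results for $n\le4$ in \cite{Moser, Melcher:05, Wang}. Weak solutions that satisfy the energy inequality agree with the classical solution as long as it exists, see \cite{Dumas-Sueur, DiFratta}. But classical solutions can break down \cite{Ding-Wang}, even for $n=2$ \cite{Xu-Zhao, Wei-Zhang-Zhou}. This leaves the question whether a smooth initial state determines the evolution after the first singularity, at least among solutions that respect \eqref{eq:energy} and \eqref{eq:local}.

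The standard examples of non-uniqueness, for LLG and for the harmonic map heat flow, do not decide this question. Coron's example \cite{Coron}, adapted to LLG in \cite{Alouges-Soyeur}, starts from a discontinuous harmonic map which is not stationary. In reverse bubbling \cite{Topping, Bertsch, Davila-delPino-Wei} the data are smooth, but the energy jumps upwards. Self-similar expanders produce several solutions that obey the local laws, see \cite{Germain-Rupflin, Germain-Ghoul-Miura} for the heat flow and \cite{Gutierrez-deLaire} for LLG on the line, but their initial data are discontinuous. For smooth corotational data there is numerical evidence that the heat flow continues uniquely past a generic singularity \cite{Biernat-Bizon}.

We show that for LLG the answer is negative, in every dimension $n\ge3$ and for every damping. Let $\m_\infty=-{\bf e}_3$. Let $\Sigma$ be the origin if $n=3$, and the sphere $\{0\}\times\mathbb{S}^{n-3}\subset\R^2\times\R^{n-2}$ if $n\ge4$. A weak solution is a map with $\m-\m_\infty\in L^\infty_tH^1_x$ and $\del_t\m\in L^2_{t,x}$ that solves \eqref{eq:LLG} in its divergence form \eqref{eq:div} below.

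\begin{theorem}
Suppose $\lambda>0$, $n\ge3$ and $N\in\N$. Then there exist a smooth map $\m_0:\R^n\to\St$, equal to $\m_\infty$ outside a compact set, times $0<T<T'$, and $N$ weak solutions of \eqref{eq:LLG} on $[0,T']\times\R^n$ with initial data $\m_0$, such that the following holds.
\begin{enumerate}
\item[(i)] Each solution $\m$ is smooth outside $\{T\}\times\Sigma$, satisfies
$$\m-\m_\infty\in C^0\left([0,T']\setminus\{T\};H^\infty(\R^n;\R^3)\right),$$
and has $\|\nabla\m(t)\|_{L^\infty}=|T-t|^{-1+o(1)}$ as $t\to T$ from either side.
\item[(ii)] Each solution satisfies
$$\m-\m_\infty\in C^0\left([0,T'];W^{1,p}(\R^n;\R^3)\right)\quad\text{for}\quad 2\le p<\tfrac52.$$
The identity \eqref{eq:energy} holds for all $0\le t_1\le t_2\le T'$, and \eqref{eq:local} holds in the sense of distributions on $(0,T')\times\R^n$.
\item[(iii)] The $N$ solutions coincide on $[0,T]$ and are pairwise different at every time $t\in(T,T']$. If $n=3$, their Hopf invariants at these times are pairwise different.
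\end{enumerate}
\end{theorem}

Thus uniqueness cannot be restored by an energy condition, by stationarity or by partial regularity. In the physical dimension even smoothness outside one point of space-time is not enough, and the data do not determine the homotopy class of the later state. By scaling, $\|\nabla\m_0\|_{L^p}$ can be made arbitrarily small for any given $p<n$. So the $L^n$ smallness in \cite{Melcher:12} cannot be replaced by smallness in such a norm, even if only uniqueness is asked for. Our data are symmetric and are selected by a shooting argument, and we do not claim that the phenomenon is generic. The construction needs both damping and precession. It applies neither to Schr\"odinger maps nor to the heat flow.

The mechanism is as follows. Write $x=(\xi,y)\in\C\times\R$ for $n=3$. In a stereographic coordinate, the maps $\xi\mapsto g/\xi^k$ with $g\in\C\setminus\{0\}$ are harmonic spheres of degree $k$. If $g$ is small and varies slowly with $(t,y)$, they form a thin tube. For $k\ge2$ the $L^2$ metric on this family is that of a flat cone, which is unfolded by the root $\phi=g^{1/k}$, and in the limit of thin tubes LLG becomes
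$$\del_t\phi=\mu\,\del_y^2\phi\qquad\text{with}\quad\mu=\lambda-i.$$
As $\mu$ is not real, the solution $y^2+2\mu t$ vanishes only at $(t,y)=(0,0)$. The corresponding tube pinches at one point. At that moment the map only sees $g=y^{2k}$, so the root can be chosen independently for $y>0$ and for $y<0$. Different choices evolve differently. The slope $\del_y\phi$ tends to zero at the pinch, so the approximation improves at small scales, and this allows us to turn the picture into exact solutions by compactness alone.

Several ingredients are borrowed. The reduction to a family of minimizers is the slow motion approximation of Manton \cite{Manton} and Ward \cite{Ward}. The excess energy we use goes back to Belavin and Polyakov \cite{Belavin-Polyakov}, and the advantage of high equivariance classes for LLG is familiar from \cite{Gustafson-Nakanishi-Tsai}. Linearizing by division by a small excess is the classical device of regularity theory, see e.g. \cite{Brakke}, and unstable modes are removed by a topological argument in the spirit of \cite{Merle-Zaag}. Singularities modelled on a lower dimensional bubble have been constructed by other methods in \cite{Davila-delPino-Pesce-Wei} for the heat flow, and in \cite{Collot-Merle-Raphael, delPino-Musso-Wei-Zhou} for semilinear heat equations.

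Section 1 collects facts on classical solutions and derives the equivariant system. Section 2 contains the estimates for thin tubes and the scaling limit. In Section 3 we construct the singularity and in Section 4 its continuations. The Theorem is deduced in Section 5. Until then the singular time is $t=0$.

\section{Classical solutions and the equivariant system}

\subsection{Local theory}
For maps into $\St$, equation \eqref{eq:LLG} can be written as
\begin{equation}\label{eq:div}
\del_t\m=\div\left(\lambda\nabla\m-\m\times\nabla\m\right)+\lambda|\nabla\m|^2\m .
\end{equation}
In the stereographic coordinate $V=(m_1+im_2)/(1+m_3)$ the operation $\m\times{}$ is multiplication by $i$. With $\mu=\lambda-i$ and the complex bilinear dot product we get
\begin{equation}\label{eq:V}
\mu^{-1}\del_tV=\Delta V-\frac{2\bar V}{1+|V|^2}\,\nabla V\cdot\nabla V.
\end{equation}
Let $H^\infty_\ast$ be the set of maps $\m:\R^n\to\St$ with $\m-\m_\infty\in H^\nu(\R^n;\R^3)$ for all $\nu$. We use the following results from \cite{Melcher:12}, Section 1.

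\begin{proposition}\label{prop:local}
Data in $H^\infty_\ast$ at time $t_0$ generate a unique maximal solution in $C^0([t_0,t_\ast);H^\infty_\ast)$, and $t_\ast<\infty$ only if $\|\nabla\m(t)\|_{L^\infty}$ is unbounded. On a bounded time interval with a given gradient bound, each Sobolev norm of a solution is bounded in terms of its data, and the $L^2$ distance of two solutions is at most a constant times their initial distance.
\end{proposition}

By interpolation, solutions depend continuously on their data in $H^\infty_\ast$ on compact subintervals of the interval of existence. By uniqueness they keep the symmetries of their data.

\begin{lemma}\label{lemma:interior}
Suppose $\m$ is a smooth solution on $[t_0,t_1]\times B_L(x_0)$ with $t_1-t_0\le L^2$ and $L|\nabla\m|\le K$. Suppose that either $t_1-t_0=L^2$, or $L^\nu|\nabla^\nu\m(t_0)|\le A_\nu$ for all $\nu$. Then $L^\nu|\nabla^\nu\m(t_1,x_0)|$ is bounded in terms of $\nu$, $K$ and the constants $A_1,A_2,\dots$
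\end{lemma}

\begin{proof}
We may take $L=1$. Testing \eqref{eq:div} with a mollifier shows that $\m$ is locally uniformly H\"older continuous in time. So after a rotation of $\St$ we have $|V|\le1$ on a backward cylinder at $(t_1,x_0)$, cut off at $t_0$, whose size depends only on $K$. There \eqref{eq:V} is a parabolic system with constant coefficients and bounded right side. The claim follows by iterating the local $L^p$ and Schauder estimates, see \cite{Lady}, Chapter VII.
\end{proof}

\subsection{Equivariant solutions}

\begin{notation}
We write $x=(\xi,x')\in\C\times\R^{n-2}$ and $\xi=re^{i\theta}$. If $n=3$ we set $y=x'$ and $b=0$. If $n\ge4$ we set $y=|x'|-1$ and $b=(n-3)/(1+y)$. The reduced variable is $z=(\xi,y)\in\R^3$, so that $|z|={\rm dist}(x,\Sigma)$ and $\Delta_x=\Delta_z+b\,\del_y$ on functions of $z$. We set
$$Z_\ell=\{r<\ell,\ |y|<\ell\},\qquad d=(y^2+|t|)^{1/2},\qquad R=\tfrac1{16}.$$
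Integrals over $Z_\ell$ refer to $dz$. We fix a smooth function $0\le\chi\le1$ of $z$, radial in $\xi$, equal to $1$ on $Z_1$ and supported in $Z_2$, and put $\chi_\ell=\chi(\cdot/\ell)$. The symbol $\simeq$ means that two quantities are comparable up to constant factors.
\end{notation}

Let $k\ge2$ be an integer, to be fixed below. We call $\m\in H^\infty_\ast$ equivariant if it is a function of $z$ and
$$g=\xi^k\,V$$
does not depend on $\theta$. Such a map equals $\m_\infty$ on the axis $\{r=0\}$. Hence $W=1/V$ is smooth near the axis, and Taylor's formula in the variable $r^2$ gives
\begin{equation}\label{eq:Taylor}
\frac1{g(\xi,y)}=\frac{2}{(k-1)!}\int_0^1(1-s^2)^{k-1}\,(\del_\xi^kW)(s\xi,y)\,s\,ds,
\end{equation}
where $\del_\xi=\frac12(\del_1-i\del_2)$. Thus $1/g$ is smooth across the axis, and it is controlled there by the derivatives of $\m$. Wherever $g$ is finite, \eqref{eq:V} is equivalent to
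\begin{equation}\label{eq:g}
\mu^{-1}\sigma\,\del_tg=\div_z(\sigma\nabla g)+b\,\sigma\,\del_yg+\frac{2\sigma g}{r^{2k}+|g|^2}\,|\nabla g|^2,
\qquad\sigma=\frac{r^{2k}}{(r^{2k}+|g|^2)^2}.
\end{equation}
For constant $G\ne0$ and $k\ge2$ we have, with a constant $0<M_k<\infty$,
\begin{equation}\label{eq:M}
M(G):=\int_{\R^2}\frac{r^{2k}}{(r^{2k}+|G|^2)^2}\,d\xi=M_k\,|G|^{\frac2k-2}.
\end{equation}
We measure the deviation from a straight holomorphic tube by the excess density
$$X=\tfrac12|B|^2+\tfrac12|\del_y\m|^2,\qquad B=\del_1\m+\m\times\del_2\m.$$
In terms of $g$ we have $|B|^2=4\sigma|\del_rg|^2$, $X=2\sigma|\nabla g|^2$ and $|\del_t\m|^2=4\sigma|\del_tg|^2$.

\begin{lemma}\label{lemma:excess}
There is a constant $c=c(\lambda,n)$ such that equivariant solutions satisfy, for $\ell\le 2R$ and $t'\le t$,
$$\int_{Z_\ell}X(t)+\frac1c\int_{t'}^t\int_{Z_\ell}|\del_t\m|^2\le\int_{Z_{2\ell}}X(t')+\frac c{\ell^2}\int_{t'}^t\int_{Z_{2\ell}}X.$$
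\end{lemma}

\begin{proof}
Let $D$ be the covariant derivative along $\m$ and $J=\m\times{}$. Since $J$ is parallel and $D_1\del_2\m=D_2\del_1\m$,
$$\Delta\m+|\nabla\m|^2\m=(D_1-JD_2)B+D_y\del_y\m+b\,\del_y\m .$$
Moreover $\del_tX=\scp{B}{(D_1+JD_2)\del_t\m}+\scp{\del_y\m}{D_y\del_t\m}$. Therefore
$$\del_tX+\tfrac{\lambda}{1+\lambda^2}|\del_t\m|^2=\del_1\scp{B}{\del_t\m}+\del_2\scp{B}{J\del_t\m}+(\del_y+b)\scp{\del_y\m}{\del_t\m}.$$
We multiply by $\chi_\ell^2$, integrate, and apply Young's inequality.
\end{proof}

\subsection{Model solutions}
For $|\zeta|=1$ and $t\ge0$ let $P_\zeta(t,y)$ be the solution of $\del_tP=\mu\,\del_y^2P$, given by convolution with the complex heat kernel, such that
$$P_\zeta(0,y)=y^2\quad\text{for }y\ge0,\qquad P_\zeta(0,y)=\zeta y^2\quad\text{for }y<0.$$
It is smooth except at the origin and parabolically homogeneous of degree two. We have $P_\zeta(t,0)=(1+\zeta)\mu t$ and $|P_\zeta-P_1|\le c\,|\zeta-1|\,d^2$. The function $P_1=y^2+2\mu t$ is also defined for $t<0$. As $\mu\notin\R$, there is $\Lambda\ge2$ with
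\begin{equation}\label{eq:Lambda}
\frac2\Lambda(s+|t|)\le|s+2\mu t|\le\frac\Lambda2(s+|t|)\quad\text{for }s\ge0,\qquad|\del_yP_\zeta|\le\Lambda d.
\end{equation}
We now fix $k\ge2N$ so large that
\begin{equation}\label{eq:k}
|P_\zeta/P_1-1|\le\tfrac14\quad\text{for}\quad\zeta\in\mathcal{Z}:=\{e^{2\pi i\kappa/k}:\kappa=0,\dots,N-1\},
\end{equation}
and we set $\eta=1/(10k^2)$. Then $\Lambda^{-1}d^2\le|P_\zeta|\le\Lambda d^2$ for $\zeta\in\mathcal{Z}$. From now on all constants may depend on $\lambda$, $n$ and $k$.

Two properties of $\del_t-\mu\Delta$ will be used, both as for the heat operator: interior derivative estimates hold, and solutions of polynomial growth are determined by their initial values.

\section{Estimates for thin tubes}

\subsection{Controlled solutions}
We do not prescribe the factor in front of the model solution, and let it vary slowly with the scale. An \emph{amplitude} is a continuous function $a$ on $(0,\infty)$, or on some $[\ell_0,\infty)$ with $\ell_0\le1$, with values in $\C\setminus\{0\}$, such that $a=1$ on $[1,\infty)$ and
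\begin{equation}\label{eq:amplitude}
|a(\ell')/a(\ell)-1|\le\eta\quad\text{whenever}\quad\tfrac12\le\ell'/\ell\le2 .
\end{equation}
We associate with $a$ the width $h$ of the tube and a local length scale $\rho$,
$$h(\ell)=|a(\ell)|\,\ell^2,\qquad\rho(t,x)=\min\{1,\ r+h(d)\}.$$
Iterating \eqref{eq:amplitude} gives
\begin{equation}\label{eq:h}
\tfrac12(\ell'/\ell)^{7/4}\le h(\ell')/h(\ell)\le2(\ell'/\ell)^{9/4}\quad\text{for}\quad\ell\le\ell',
\end{equation}
so that $\frac12\ell^{9/4}\le h(\ell)\le2\ell^{7/4}$ for $\ell\le1$. Distinguishing the cases $\ell'\le2\ell$ and $\ell'>2\ell$, we find $\min\{1,h(\ell')\}\le c\,(\min\{1,h(\ell)\}+|\ell-\ell'|)$. Hence, with absolute constants,
\begin{equation}\label{eq:rho}
\begin{split}
&\rho(t',\tilde x)\simeq\rho(t,x)\quad\text{if}\quad|\tilde x-x|+|t'-t|^{1/2}\le c_0\,\rho(t,x),\\
&h\big(|z|+|t|^{1/2}\big)\le c\,\rho\quad\text{and}\quad\rho\le3\big(|z|+|t|^{1/2}\big)\quad\text{if}\quad|z|+|t|^{1/2}\le1 .
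\end{split}
\end{equation}
We may assume $c_0\le\frac13$.

Let $I=[t_0,t_1]$ be contained in $[-R^2,0)$ or in $(0,R^2]$. In the first case let $P=P_1$, and in the second let $P=P_\zeta$ for some $\zeta\in\mathcal{Z}$. Let $a$ be an amplitude whose domain contains $|t|^{1/2}$ for all $t\in I$.

\begin{definition}
For $\eta'\le2\eta$, an equivariant solution $\m\in C^0(I;H^\infty_\ast)$ is $(K,\eta')$-controlled if for all $t\in I$
\begin{enumerate}
\item[(C1)] $\rho\,|\nabla\m|\le K$ on $\R^n$;
\item[(C2)] $\int_{Z_\ell}X\le K|a(\ell)|^2\ell^3$ for $|t|^{1/2}\le\ell\le R$;
\item[(C3)] for $|y|\le R$ we have $g|_{r=0}=\phi^k$ with $\big|\phi/(a(d)P)-1\big|\le\eta'$.
\end{enumerate}
Given $A=(A_0,A_1,\dots)$, its data are $A$-prepared if at time $t_0$
$$\rho^\nu|\nabla^\nu\m|\le A_\nu\quad\text{for }\nu\ge1,\qquad\int_{Z_\ell}X\le A_0|a(\ell)|^2\ell^3\quad\text{for }|t_0|^{1/2}\le\ell\le2R.$$
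\end{definition}

Since $2\eta<\sin(\pi/k)$, the root $\phi=\phi(t,y)$ in (C3) is unique and continuous, and $|\phi|\simeq h(d)$. Also $\int_{Z_{2R}}\rho^{-2}\le c$. So excess bounds for $R\le\ell\le2R$ follow from the gradient bounds.

\subsection{Structure of the tube}

\begin{lemma}\label{lemma:structure}
Given $K$ and $A$, the following holds uniformly for all $(K,2\eta)$-controlled solutions with $A$-prepared data.
\begin{enumerate}
\item[(a)] $\rho^\nu|\nabla^\nu\m|\le c_\nu$ on $I\times\R^n$. For $\ell\le R$ the $H^\nu$ norm of $\m(t)-\m_\infty$ outside $Z_{2\ell}$ is bounded in terms of $\ell$, $\nu$ and the $H^\nu$ norm of $\m(t_0)-\m_\infty$ outside $Z_\ell$.
\item[(b)] $\rho^2X\to0$ and $\rho^{-k}(g-\phi^k)\to0$ as $|z|+|t|\to0$.
\item[(c)] There is $\ell_\ast>0$ such that for $|t|\le\ell_\ast^2$ and $z\in Z_{\ell_\ast}$
$$r^k+|g|\simeq\rho^k,\qquad\rho\,|\nabla\m|\le c_\ast,\qquad|\nabla^\nu g|\le c_\nu\,\rho^{k-\nu}.$$
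The constants in the first two relations do not depend on $K$ and $A$.
\item[(d)] For $|t|^{1/2}\le\ell\le\ell_\ast$ there is a function $v\ge0$ on $Z_\ell$ with
$$\min\{1,|V|\}\le c\left(1+\frac r{h(\ell)}\right)^{-k}+v,\qquad\int_{Z_\ell}\frac{v^2}{r^2}\le c\,|a(\ell)|^2\ell^3.$$
In particular $\int_{Z_\ell}\sigma|g|^2\le c\,h(\ell)^2\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The pointwise bounds follow from (C1), \eqref{eq:rho} and Lemma \ref{lemma:interior}. Outside $Z_\ell$ we may then read \eqref{eq:div} as a linear system for $\m-\m_\infty$ whose coefficients have bounded derivatives of all orders. We apply $\del^\beta$ with $|\beta|\le\nu$ and test with $(1-\chi_\ell)^2\del^\beta(\m-\m_\infty)$. The skew-symmetric term of top order drops out. The terms containing $\nabla\chi_\ell$ are bounded, as they live on a bounded set. Young's and Gronwall's inequalities give the second claim.

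(b) Let $\ell=2(|z|+|t|^{1/2})$ be small. By \eqref{eq:rho} the ball of radius $c_0\rho$ about $z$ lies in $Z_\ell$, and $h(\ell)\le c\rho$. So (C2) gives
\begin{equation}\label{eq:subcritical}
\frac1\rho\int_{B_{c_0\rho}(z)}X\le\frac{K\,h(\ell)^2}{\ell\,\rho}\le c\,\frac{h(\ell)}\ell\le c\,\ell^{3/4}.
\end{equation}
Since $|\nabla X|\le c\rho^{-3}$ on this ball, $\rho^2X\to0$.

Next take any sequence of solutions and of points $(t_j,y_j)\to0$, and let $\phi_j$ be the value of $\phi$ there. By (a), a subsequence of the maps $\xi\mapsto\m_j(t_j,\phi_j\xi,y_j)$ converges locally smoothly on $\R^2$. The limit has $B=0$, so its coordinate $W$ is meromorphic. It is equivariant, and $\del_\xi^kW(0)=k!$ by \eqref{eq:Taylor}. Hence $W=\xi^k$. Using \eqref{eq:Taylor} again, we conclude that for each fixed $S\ge2$
$$g/\phi^k\to1\quad\text{uniformly in}\quad r\le S|\phi|\quad\text{as}\quad|y|+|t|\to0 .$$
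In particular $|V|\le2S^{-k}$ at $r=S|\phi|$. As long as $|V|\le1$ we have $r^{-k}|\del_rg|\le|B|$, and hence
$$r\,\del_r|V|\le-k|V|+\rho\sqrt{2X}.$$
Therefore the bound $|V|\le2S^{-k}$ persists for larger $r$ in the region where $\rho\sqrt{2X}<2kS^{-k}$. There $|g-\phi^k|\le3S^{-k}r^k$. Since $S$ is arbitrary, (b) follows.

(c) The first relation follows from (b) and $r+|\phi|\simeq\rho$. The second follows from the first and from
$$|\nabla\m|\le c\left(\sqrt X+\frac{|\del_\theta\m|}r\right),\qquad\frac{|\del_\theta\m|}r=\frac{2k\,r^{k-1}|g|}{r^{2k}+|g|^2}.$$
Where $r\ge|\phi|$, the function $V$ is bounded and $r\simeq\rho$, so the bounds for $g=\xi^kV$ follow from (a). Where $r\le|\phi|$, the function $W$ is bounded and $|g|\simeq\rho^k$, and they follow from (a) and \eqref{eq:Taylor}.

(d) Let $r_0=h(\ell)$. By (c) we have $|V|\le c$ and $\sigma\simeq r^{-2k}$ on $Z_\ell\cap\{r\ge r_0\}$. Put $v=r^{-k}|g-g|_{r=r_0}|$ there, and $v=0$ elsewhere. The pointwise bound is then clear. The integral bound follows from (C2) and Hardy's inequality
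$$\int_{r_0}^\ell|w|^2r^{-2k-1}\,dr\le\frac1{k^2}\int_{r_0}^\ell|w'|^2r^{1-2k}\,dr\quad\text{for}\quad w(r_0)=0 .$$
Finally $\sigma|g|^2=|V|^2/(1+|V|^2)^2\le\min\{1,|V|\}^2$.
\end{proof}

Estimate \eqref{eq:subcritical} is where the three-dimensional geometry enters. The excess at the parabolic scale $\ell$ controls the solution at the much smaller scale of the tube.

\subsection{The scaling limit}\label{sec:limit}
Let $\m_j$ be $(K,2\eta)$-controlled on $[s_j,t_j]$ with amplitudes $a_j$, a common model $P$, and $A$-prepared data. Let $\ell_j\to0$ with $\ell_j^2\ge|t_j|$. Then $\eps_j=|a_j(\ell_j)|\,\ell_j\to0$. On the interval $I_j=\ell_j^{-2}[s_j,t_j]$ we define
$$\Phi_j(t,y)=\frac{\phi_j(\ell_j^2t,\ell_jy)}{a_j(\ell_j)\,\ell_j^2},\qquad U_j(t,z)=\frac{V_j(\ell_j^2t,\ell_jz)}{\eps_j},\qquad Y_j(t,z)=\frac{\ell_j^2}{\eps_j^2}\,X_j(\ell_j^2t,\ell_jz),$$
and we extend $\Phi_j$ and $U_j$ to be constant in time on either side of $I_j$. Passing to a subsequence, we assume that the endpoints of $I_j$ converge to $s_\infty\in[-\infty,1]$ and $t_\infty\in[-1,1]$. We require that no field outside the tube is present initially:
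\begin{equation}\label{eq:outer}
\text{if }s_\infty>-\infty,\text{ then }U_j(s_j/\ell_j^2,\cdot)\to0\text{ in }L^2_\loc(\{r>0\}).
\end{equation}

\begin{proposition}\label{prop:limit}
Under these assumptions the following holds along a subsequence.
\begin{enumerate}
\item[(i)] $U_j\to0$ in $L^2_\loc(\{r>0\})$, locally uniformly in time.
\item[(ii)] $\Phi_j$ converges locally uniformly to a continuous function $\Phi$. For $s_\infty<t<t_\infty$ it satisfies $|\Phi|\le c\,(1+d)^{9/4}$ and
$$\del_t\Phi=\mu\,\del_y^2\Phi .$$
\item[(iii)] With $M_k$ from \eqref{eq:M},
$$\limsup_{j\to\infty}\int_{I_j\cap[-2,1]}\int_{Z_2}Y_j\le2k^2M_k\int_{(s_\infty,t_\infty)\cap(-2,1)}\int_{-3}^3|\del_y\Phi|^2.$$
\end{enumerate}
\end{proposition}

\begin{proof}
We work with the rescaled solution $\m_j(\ell_j^2t,\ell_jz)$ and mostly omit the index $j$. The coefficient $b$ now tends to zero locally uniformly. After a rotation of $\St$ about ${\bf e}_3$ we have $g=\eps^k\Phi_j^k$ on the axis. By (C3) and \eqref{eq:h},
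\begin{equation}\label{eq:Phi_bounds}
c^{-1}\min\{d^{7/4},d^{9/4}\}\le|\Phi_j|\le c\,\max\{d^{7/4},d^{9/4}\}\quad\text{for }t\in I_j.
\end{equation}
Fix $L\ge1$. For large $j$ and $t\in I_j$ with $|t|\le L^2$, condition (C2) and Lemmas \ref{lemma:excess} and \ref{lemma:structure} give
\begin{gather}
\int_{Z_L}\left(\sigma|\nabla g|^2+\frac{v^2}{r^2}\right)\le c\,\eps^2L^{7/2},\qquad\int_{I_j\cap[-L^2,L^2]}\int_{Z_L}\sigma|\del_tg|^2\le c_L\,\eps^2,\label{eq:bounds}\\
\min\{1,|V|\}\le c_L\,(1+r/\eps)^{-k}+v,\qquad|g-\eps^k\Phi_j^k|\le o(1)\,(r+\eps)^k\quad\text{on }Z_L.\label{eq:pointwise}
\end{gather}

\emph{Step 1: the outer field.}
On compact subsets of $\{r>0\}$ the function $V$ is bounded and $\sigma\simeq1$. By \eqref{eq:bounds} and \eqref{eq:pointwise}, $U_j$ is bounded there in $L^\infty_tH^1_z\cap H^1_tL^2_z$, locally in time. So a subsequence converges in $L^2_\loc(\{r>0\})$, locally uniformly in time, to a limit $U$. The nonlinear term in \eqref{eq:V} is $O(\eps^2)$ in $L^1_\loc(\{r>0\})$. Hence $\del_tU=\mu\Delta U$ for $r>0$ and $s_\infty<t<t_\infty$. Since $k\ge2$, the first term in \eqref{eq:pointwise} is $o(\eps)$ away from the axis, and so
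\begin{equation}\label{eq:U}
\int_{Z_L}\frac{|U(t)|^2}{r^2}\le c\,L^{7/2}\quad\text{for}\quad|t|\le L^2.
\end{equation}
Cutting off a test function in $\{r<r_1\}$ causes an error of order $\|U/r\|_{L^2(\{r<r_1\})}$, taken over its support, which tends to zero with $r_1$. Thus $U$ solves the equation across the axis.

If $s_\infty>-\infty$, then $U$ is continuous in time with values in $L^2_\loc(\R^3)$, grows polynomially, and vanishes initially by \eqref{eq:outer}. So $U=0$. If $s_\infty=-\infty$, interior estimates and \eqref{eq:U} give $|\nabla^2U|\le c\,L^{-3/4}$ at any point and for all large $L$. So $U$ is affine in $z$. As $e^{ik\theta}U$ is independent of $\theta$ and $k\ge2$, again $U=0$. This proves (i).

\emph{Step 2: compactness of $\Phi_j$.}
Let $G_j(t,y)$ be the mean of $\eps^{-k}g$ over the annulus $\eps<r<2\eps$. By \eqref{eq:pointwise}, $G_j-\Phi_j^k\to0$ locally uniformly, and $\sigma\ge c_L^{-1}\eps^{-2k}$ on this annulus. By \eqref{eq:bounds}, $G_j$ is therefore locally bounded in $L^\infty_tH^1_y\cap H^1_tL^2_y$, and hence in a H\"older space. So along a subsequence $\Phi_j^k$ converges locally uniformly to a function $G\in H^1_\loc$. Continuous $k$-th roots of an equicontinuous family are equicontinuous, because the components of the preimage of a small disc under $w\mapsto w^k$ are small. Thus we may assume $\Phi_j\to\Phi$ locally uniformly, with $\Phi^k=G$. The bounds \eqref{eq:Phi_bounds} pass to the limit. Since $0\notin(s_\infty,t_\infty)$, we have $\Phi\ne0$ for $s_\infty<t<t_\infty$.

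\emph{Step 3: strong convergence of the gradient.}
Fix a compact interval $I'\subset(s_\infty,t_\infty)$ and $L\ge3$. We set
$$\Omega=I'\times Z_L,\qquad\|F\|^2=\eps^{-2}\int_\Omega\sigma|F|^2,\qquad w=g-\eps^kG .$$
By \eqref{eq:pointwise} and since $G\ne0$, we have uniformly on $\Omega$
\begin{equation}\label{eq:w_small}
\frac{|w|}{(r+\eps)^k}\to0,\qquad\frac{|g|\,|w|}{r^{2k}+|g|^2}\to0,\qquad\frac{r^{2k}+|g|^2}{r^{2k}+\eps^{2k}|G|^2}\to1 .
\end{equation}
In the stretched variable $\hat\xi=\xi/\eps$, with $\hat r=|\hat\xi|$, this means that
$$\eps^{-2}\sigma|F|^2\,d\xi=(1+o(1))\,\hat\sigma\,|\eps^{-k}F|^2\,d\hat\xi,\qquad\hat\sigma=\frac{\hat r^{2k}}{(\hat r^{2k}+|G|^2)^2}.$$
By \eqref{eq:bounds} and \eqref{eq:M}, the norms $\|\nabla g\|$, $\|\del_tg\|$, $\|\nabla w\|$ and $\|\del_tw\|$ are bounded. Since $\eps^{-k}w\to0$ for bounded $\hat r$, it follows that
\begin{equation}\label{eq:weak}
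\sqrt{\hat\sigma}\,\eps^{-k}\del_yw\rightharpoonup0\quad\text{and}\quad\sqrt{\hat\sigma}\,\eps^{-k}\del_tw\rightharpoonup0\quad\text{in }L^2(dt\,d\hat\xi\,dy),
\end{equation}
where these functions are extended by zero outside $\Omega$.

We claim that $\|w\|\to0$. Let $S$ be large and $r_1$ small. The region $r\le S\eps$ contributes $o(1)$ by \eqref{eq:w_small}. Elsewhere we use $\sigma|w|^2\le2\min\{1,|V|\}^2+c\,(\eps/r)^{2k}$. By \eqref{eq:bounds} and \eqref{eq:pointwise}, the region $S\eps\le r\le r_1$ contributes at most $c\,(S^{2-2k}+r_1^2)$ to $\|w\|^2$. The region $r\ge r_1$ contributes $o(1)$ by Step 1. The claim follows.

Now let $\psi\in C^\infty_0(\Omega)$ be real, and test \eqref{eq:g} with $\eps^{-2}\psi^2\bar w$. The terms containing $\del_tg$, $b$ or $\nabla\psi$ are bounded by $c\,\|w\|$. The quadratic term tends to zero by \eqref{eq:w_small}. Hence
$$\eps^{-2}\int_\Omega\sigma\,\psi^2\,\nabla g\cdot\nabla\bar w\to0 .$$
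By \eqref{eq:weak} the same is true with $\eps^kG$ in place of $g$. Subtracting, we obtain
\begin{equation}\label{eq:strong}
\|\psi\,\nabla w\|\to0 .
\end{equation}

\emph{Step 4: passage to the limit.}
By \eqref{eq:strong} and \eqref{eq:M},
$$\int_\Omega\psi^2\,Y_j\to2\iint\psi^2|_{r=0}\,M(G)\,|\del_yG|^2\,dy\,dt=2k^2M_k\iint\psi^2|_{r=0}\,|\del_y\Phi|^2\,dy\,dt .$$
By \eqref{eq:bounds}, a set of times contributes at most a constant times its measure. Exhausting the time interval we obtain (iii).

Let $\Theta\in C^\infty_0((s_\infty,t_\infty)\times\R)$ and $\Psi=k\Phi^{k-1}\Theta$, a continuous function in $H^1$. We test \eqref{eq:g} with $\eps^{k-2}\bar\Psi$ times a cut-off in $r$ that equals $1$ near $r=0$. The term containing the derivative of the cut-off is $O(\eps^{k-1})$. In the other terms we use \eqref{eq:w_small}, \eqref{eq:weak}, \eqref{eq:strong} and dominated convergence. Since
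$$\int_{\R^2}\frac{2\,\hat\sigma\,G}{\hat r^{2k}+|G|^2}\,d\hat\xi=-\del_{\bar G}M(G)=\left(1-\frac1k\right)\frac{M(G)}{\bar G},$$
the result is
$$\iint M(G)\left\{\mu^{-1}\del_tG\,\bar\Psi+\del_yG\,\del_y\bar\Psi-\left(1-\frac1k\right)|\del_yG|^2\,\frac{\bar\Psi}{\bar G}\right\}dy\,dt=0 .$$
We insert $G=\Phi^k$ and $M(G)=M_k|\Phi|^{2-2k}$. The two terms containing $|\del_y\Phi|^2$ cancel, and what remains is
$$k^2M_k\iint\left(\mu^{-1}\del_t\Phi\,\bar\Theta+\del_y\Phi\,\del_y\bar\Theta\right)dy\,dt=0 .$$
This proves (ii).
\end{proof}

\subsection{Improvement of the bounds}

\begin{lemma}\label{lemma:improve}
Given $A$ there is $K_\ast>A_0+A_1$ with the following property, for every $K$. Let $\m_j$ be as in Section \ref{sec:limit}, with $s_j,t_j\to0$. Suppose that for every subsequence and every choice of the scales $\ell_j$, condition \eqref{eq:outer} holds and every limit $\Phi$ satisfies
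$$|\del_y\Phi|\le4\Lambda\quad\text{for}\quad|y|\le3\quad\text{and}\quad t\in(s_\infty,t_\infty)\cap(-2,1).$$
Then, for large $j$, conditions {\rm (C1)} and {\rm (C2)} hold at time $t_j$ with $K_\ast$ in place of $K$. Moreover $\phi_j(t_j,\cdot)-\phi_j(s_j,\cdot)\to0$ locally uniformly in $0<|y|\le R$.
\end{lemma}

\begin{proof}
At a fixed distance from $\Sigma$ the function $\rho$ is bounded below. There Lemma \ref{lemma:structure}(a) and the equation bound $\del_t\nabla^\nu\m_j$ for every $\nu$. By \eqref{eq:Taylor} this gives the last assertion.

Consider (C1) along a sequence of points $x_j$. If $x_j$ approaches $\Sigma$, then $\rho|\nabla\m_j|\le c_\ast$ by Lemma \ref{lemma:structure}(c). If $x_j$ stays away from $\Sigma$, then $\nabla\m_j(t_j,x_j)=\nabla\m_j(s_j,x_j)+o(1)$, and \eqref{eq:rho} gives the bound $cA_1+o(1)$.

Consider (C2) along a sequence of radii $\ell_j$. If they stay away from zero, we apply Lemma \ref{lemma:excess} with $t'=s_j$. The time integral tends to zero, and we obtain (C2) with the constant $cA_0+o(1)$. If $\ell_j\to0$, we apply Lemma \ref{lemma:excess} to the rescaled solution with $\ell=1$. If $|I_j|\le1$ we take for $t'$ the left endpoint of $I_j$. Otherwise we average over all $t'$ in the last unit interval of $I_j$. In both cases
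$$\frac1{|a_j(\ell_j)|^2\ell_j^3}\int_{Z_{\ell_j}}X_j(t_j)\le cA_0+c\int_{I_j\cap[-2,1]}\int_{Z_2}Y_j .$$
By Proposition \ref{prop:limit}(iii), the upper limit of the right side is at most $cA_0+c\Lambda^2$. None of these bounds depends on $K$, and we take $K_\ast$ larger than all of them.
\end{proof}

\section{Formation of the singularity}

\subsection{Initial data}
Let $\gamma=\eta/(20\Lambda)$ and $0<\delta\le R$. For $\alpha=(\alpha_0,\alpha_1)\in\C^2$ with $|\alpha|\le\gamma$ we prescribe, at time $t=-\delta^2$,
\begin{equation}\label{eq:data}
W=\chi_{4R}\left(\frac\xi q\right)^k,\qquad q=y^2-2\mu\delta^2+\alpha_0\delta^2+\alpha_1\delta y+1-\chi_{2R}.
\end{equation}
By \eqref{eq:Lambda} we have $|q|\simeq y^2+\delta^2+1-\chi_{2R}$. So \eqref{eq:data} defines a smooth equivariant map that equals $\m_\infty$ outside $Z_{1/2}$.

These data are $A$-prepared for any amplitude equal to $1$ on $[\delta,\infty)$, with $A$ independent of $\delta$ and $\alpha$. Indeed, on $Z_{4R}$ the map is a smooth function of $(\xi,q)\in\C^2\setminus\{0\}$ which is homogeneous of degree zero, and $r+|q|\simeq\rho$. Outside $Z_{4R}$ we have $|q|\simeq1$. This gives the derivative bounds. On $Z_{2R}$ we have $g=q^k$ with $q=q(y)$. There \eqref{eq:M} gives $\int X\,d\xi\le2k^2M_k|\del_yq|^2\le c\,d^2$, and hence the excess bound. We fix
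$$K=2K_\ast$$
with $K_\ast$ from Lemma \ref{lemma:improve}.

Let $\m$ be the solution with data \eqref{eq:data}. As long as $g$ is finite on the axis for $|y|\le R$, let $\phi$ be its continuous $k$-th root with initial values $q$. For $\ell\le\delta$ we define $a(\ell)\in\C$ and $u(\ell)=(u_0,u_1)\in\C^2$ by interpolation at three points,
\begin{equation}\label{eq:modulation}
\phi(-\ell^2,y)=a(\ell)\left(P_1(-\ell^2,y)+u_0\ell^2+u_1\ell y\right)\quad\text{for}\quad y\in\{-\ell,0,\ell\}.
\end{equation}
Thus $2\ell^2a(\ell)$ is a second difference of $\phi$, and $u$ is defined when $a\ne0$. We have $a(\delta)=1$ and $u(\delta)=\alpha$, and we set $a=1$ on $[\delta,\infty)$.

We call $t\in[-\delta^2,0)$ a \emph{good time} if all of this is defined on $[-\delta^2,t]$ and
\begin{itemize}
\item $a$ is an amplitude on $[|t|^{1/2},\infty)$, and $|u|\le6\gamma$ on $[|t|^{1/2},\delta]$;
\item $\m$ is $(K,\eta)$-controlled on $[-\delta^2,t]$, with this amplitude and this root $\phi$.
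\end{itemize}
The time $-\delta^2$ is good.

\subsection{A priori estimates}

\begin{lemma}\label{lemma:polynomial}
Let $t_j$ be good times for parameters $(\delta_j,\alpha_j)$, and let $\ell_j\to0$ with $\ell_j^2\ge|t_j|$. Then \eqref{eq:outer} holds, and every limit in Proposition \ref{prop:limit} has the form
$$\Phi=P_1+\beta_0+\beta_1y\quad\text{with}\quad|(\beta_0,\beta_1)|\le6\gamma .$$
If $\ell_j'\ge|t_j|^{1/2}$ and $\ell_j'/\ell_j\to\vartheta\in(0,\infty)$, then $a_j(\ell_j')/a_j(\ell_j)\to1$. If in addition $\ell_j'\le\delta_j$, then $u_j(\ell_j')\to(\beta_0/\vartheta^2,\beta_1/\vartheta)$.
\end{lemma}

\begin{proof}
Suppose first $s_\infty>-\infty$, that is $\delta_j\le c\,\ell_j$. Then $|a_j(\ell_j)|\simeq1$. The rescaled data satisfy $|V|\le c\,\eps_j^k$ on compact subsets of $\{r>0\}$, which gives \eqref{eq:outer}. The initial values of $\Phi_j$ are quadratic polynomials. By uniqueness for the limit equation,
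$$\Phi=\beta_2P_1+\beta_0+\beta_1y\quad\text{with}\quad\beta_2=\lim1/a_j(\ell_j).$$
If $s_\infty=-\infty$, then interior estimates and $|\Phi|\le c\,(1+d)^{9/4}$ give $\del_y^3\Phi=0$. So $\Phi$ has the same form, with some $\beta_2$.

In both cases $a_j(\ell_j')/a_j(\ell_j)\to\beta_2$. For $\ell_j'\le\delta_j$ this follows by taking second differences in \eqref{eq:modulation}, and for $\ell_j'>\delta_j$ it follows from $a_j(\ell_j')=1$. The choice $\ell_j'=\ell_j$ shows $\beta_2=1$. The convergence of $u_j$ now follows from \eqref{eq:modulation}. If $\ell_j\le\delta_j$ along a subsequence, then $(\beta_0,\beta_1)$ is the limit of $u_j(\ell_j)$. Otherwise it is the limit of $(\alpha_{j,0}\,\delta_j^2/\ell_j^2,\ \alpha_{j,1}\,\delta_j/\ell_j)$. In either case its norm is at most $6\gamma$.
\end{proof}

We write $\mathcal{D}_\vartheta={\rm diag}(\vartheta^2,\vartheta)$.

\begin{lemma}\label{lemma:bootstrap}
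If $\delta$ is small enough, then the following holds for all $|\alpha|\le\gamma$ and every good time $t=-\ell^2$. Conditions {\rm (C1)--(C3)} hold at time $t$ with the constants $(K/2,\eta/2)$. For $\ell\le\ell'\le2\ell$ we have $|a(\ell')/a(\ell)-1|\le\eta/4$, and
\begin{equation}\label{eq:u}
|u(\ell)-\mathcal{D}_{\ell'/\ell}\,u(\ell')|\le\gamma\quad\text{if}\quad\ell'\le\delta .
\end{equation}
\end{lemma}

\begin{proof}
Suppose one assertion fails at good times $t_j$ for a sequence $\delta_j\to0$. By Lemma \ref{lemma:polynomial} the hypotheses of Lemma \ref{lemma:improve} hold, so (C1) and (C2) do not fail. Lemma \ref{lemma:polynomial} with $\ell_j=|t_j|^{1/2}$ shows that the assertions on $a$ and $u$ do not fail. So (C3) fails at points $y_j$.

If $y_j$ stays away from zero, then $a_j(d)=1$ there, and $\phi_j/P_1\to1$ by \eqref{eq:data} and the last assertion of Lemma \ref{lemma:improve}. If $y_j\to0$, we choose $\ell_j=d(t_j,y_j)$. Then $\phi_j/(a_j(d)P_1)$ subconverges to the value of $\Phi/P_1$ at a point with $d=1$. This value differs from $1$ by at most $6\sqrt2\,\gamma\Lambda<\eta/2$. Both cases give a contradiction.
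\end{proof}

\subsection{Choice of the parameters}

\begin{proposition}\label{prop:singular}
There exist $\delta$ and $\alpha$ for which every $t\in[-\delta^2,0)$ is good. The solution extends smoothly to $t=0$ outside $\Sigma$. Its trace $\m_\ast$ satisfies $\m_\ast-\m_\infty\in H^\infty$ outside every neighbourhood of $\Sigma$. Let $V_\ast$ be the coordinate of $\m_\ast$ and $Q(y)=\phi(0,y)/(a(|y|)\,y^2)$. Then $|Q-1|\le\eta$ for $0<|y|\le R$, and as $\ell\to0$
\begin{equation}\label{eq:asymptotics}
\begin{gathered}
\sup_{\ell\le\ell'\le2\ell}\left|\frac{a(\ell')}{a(\ell)}-1\right|\to0,\qquad Q(\pm\ell)\to1,\\
\frac{V_\ast(\ell\,\cdot)}{|a(\ell)|\,\ell}\to0\quad\text{in }L^2_\loc(\{r>0\}).
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
Fix $\delta$ as in Lemma \ref{lemma:bootstrap}. The good times form an interval. It is closed in $[-\delta^2,0)$, because (C1) and Proposition \ref{prop:local} exclude a breakdown before $t=0$. By Lemma \ref{lemma:bootstrap} and continuity, it extends beyond any good time $-\ell^2$ with $|u(\ell)|<6\gamma$. If $-\ell^2$ is good and $|u(\ell)|\le\gamma$, then \eqref{eq:u} keeps $|u|\le5\gamma$ down to $\ell/2$. So $-\ell^2/4$ is good.

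Let $u^j=u(2^{-j}\delta)$ and $\mathcal{D}=\mathcal{D}_2$. Put $\mathcal{A}_0=\{|\alpha|\le\gamma\}$ and $\mathcal{A}_{j+1}=\{\alpha\in\mathcal{A}_j:|u^{j+1}|\le\gamma\}$. By induction, for $\alpha\in\mathcal{A}_j$ the time $-4^{-j-1}\delta^2$ is good, $u^{j+1}$ is a continuous function on $\mathcal{A}_j$, and $\mathcal{A}_{j+1}$ is compact. By \eqref{eq:u} the function
$$f^j=u^{j+1}-\mathcal{D}u^j$$
maps $\mathcal{A}_j$ into the ball $\mathcal{A}_0$. By Tietze's theorem we extend it to a continuous map of $\mathcal{A}_0$ into itself, taking zero if $\mathcal{A}_j$ is empty. Since $\|\mathcal{D}^{-1}\|=\frac12$, the series
$$F^j(\alpha)=-\sum_{\nu\ge0}\mathcal{D}^{-\nu-1}f^{j+\nu}(\alpha)$$
define continuous maps of $\mathcal{A}_0$ into itself, and $F^{j+1}=\mathcal{D}F^j+f^j$. By Brouwer's theorem $F^0$ has a fixed point $\alpha$. Induction shows that $u^j=F^j(\alpha)$ and $\alpha\in\mathcal{A}_j$ for all $j$. Hence all times are good.

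The claims on the extension to $t=0$ follow from Lemma \ref{lemma:structure}(a), and the bound on $Q$ follows from (C3). Given $\ell_j\to0$, we apply Lemma \ref{lemma:polynomial} to this fixed solution, with $t_j/\ell_j^2\to0$. Since $u$ is bounded, $(\beta_0/\vartheta^2,\beta_1/\vartheta)$ is bounded for $\vartheta>0$. So $\beta_0=\beta_1=0$ and $\Phi=P_1$. This proves the first relation in \eqref{eq:asymptotics}. Together with Proposition \ref{prop:limit}(i) it also proves the other two, with time $t_j$ in place of time $0$. As $t_j$ may tend to zero as fast as we please, they hold at time $0$.
\end{proof}

We set $Q(0)=1$, so that $Q$ is continuous. The bounds (C1), (C2) and those of Lemma \ref{lemma:structure} pass to $\m_\ast$ outside $\Sigma$. From now on $a$ is the amplitude of this solution.

\section{Continuation beyond the singular time}

We fix $\zeta\in\mathcal{Z}$ and use the model $P_\zeta$. The link with the past is the identity
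\begin{equation}\label{eq:link}
P_\zeta(0,y)^k=y^{2k}=P_1(0,y)^k .
\end{equation}

\subsection{Regularized data}

\begin{lemma}\label{lemma:gluing}
For small $s>0$ there are equivariant maps $\m_s\in H^\infty_\ast$, equal to $\m_\ast$ outside $Z_{2L}$ with $L=L(s)\to0$, that have the following properties as data at time $s$.
\begin{enumerate}
\item[(i)] They are $A'$-prepared, with $A'$ independent of $s$.
\item[(ii)] On the axis $g_s=\left(a(d)\,P_\zeta\,Q_s\right)^k$ for $|y|\le R$, where $Q_s\to Q$ uniformly as $s\to0$.
\item[(iii)] $|V_s|\le|V_\ast|+c\,(h(d+r)/r)^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:asymptotics} we can choose $L\to0$ such that $L/\sqrt s\to\infty$ and $a(\ell)/a(\sqrt s)\to1$ uniformly for $\sqrt s\le\ell\le3L$. Let $g_\ast$ and $\sigma_\ast$ belong to $\m_\ast$. On $Z_{2L}$ we define
$$g_s=\chi_L\,q^k+(1-\chi_L)\,g_\ast,\qquad q=a(\sqrt s)\,P_\zeta(s+r^2,y).$$
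With $D=(s+|z|^2)^{1/2}$, homogeneity gives $|q|\simeq h(D)$ and $|\nabla^\nu q|\le c_\nu h(D)D^{-\nu}$ on $Z_{2L}$. This proves (iii). By \eqref{eq:rho} it also gives $r+|q|\simeq\rho$ and $|\nabla^\nu q^k|\le c_\nu\rho^{k-\nu}$, where $\rho=\rho(s,\cdot)$. Outside $Z_L$ we have $\rho\simeq\rho(0,\cdot)$.

On $Z_{2L}\setminus Z_L$ we have $\rho\simeq r+h(L)$. In the part of this set where $r\le h(L)$ we have $|y|\ge L$ and $s+r^2=o(y^2)$. There both $q^k$ and $g_\ast$ equal $(1+o(1))(a(|y|)y^2)^k$, by \eqref{eq:link}, \eqref{eq:asymptotics} and Lemma \ref{lemma:structure}(b). In the remaining part $r\simeq\rho$. Together with Lemma \ref{lemma:structure}(c) we conclude that on all of $Z_{2L}$
$$r^k+|g_s|\simeq\rho^k,\qquad|\nabla^\nu g_s|\le c_\nu\,\rho^{k-\nu}.$$
As $\m_s$ is a smooth function of $(\xi^k,g_s)\in\C^2\setminus\{0\}$ which is homogeneous of degree zero, the derivative bounds in (i) follow.

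For the excess we note that $\sigma_s\le c\rho^{-2k}$, and that $\sigma_s\simeq\sigma_\ast$ on $Z_{2L}\setminus Z_L$. For $\sqrt s\le\ell\le2L$ and $|y|<\ell$ we split the integral at $r=d$ and obtain from \eqref{eq:h}
$$\int_{r<\ell}\sigma_s|\nabla q^k|^2\,d\xi\le c\,\frac{h(d)^2}{d^2}+c\int_d^{2\ell}\left(\frac{h(r)}r\right)^{2k}\frac{dr}r\le c\,|a(\ell)|^2\ell^2 .$$
The term $(1-\chi_L)\nabla g_\ast$ is controlled by (C2) for $\m_\ast$. By Lemma \ref{lemma:structure}(d), the term containing $\nabla\chi_L$ contributes at most
$$\frac c{L^2}\int_{Z_{2L}\setminus Z_L}\left(\frac{h(L)^{2k}}{(r+h(L))^{2k}}+\sigma_\ast|g_\ast|^2\right)\le c\,|a(L)|^2L^3,$$
and it occurs only if $\ell>L$. Since $|a(\ell)|^2\ell^3$ is increasing up to a constant factor, the excess bound in (i) follows for all $\ell$.

For $|y|\le L$ we have $Q_s=a(\sqrt s)/a(d)$, and both $Q_s$ and $Q$ tend to $1$ uniformly. For $L\le|y|\le R$ we have $a(d)P_\zeta(s,y)=(1+o(1))\,a(|y|)P_\zeta(0,y)$ uniformly. Now (ii) follows from \eqref{eq:link} and the above description of $q^k$ and $g_\ast$.
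\end{proof}

\subsection{Uniform time of existence}

\begin{proposition}\label{prop:continuation}
There exist $K'$ and $t_+>0$ such that, for all small $s$, the solution with data $\m_s$ at time $s$ exists on $[s,t_+]$ and is $(K',2\eta)$-controlled there.
\end{proposition}

\begin{proof}
Let $K'=2K_\ast$, where $K_\ast$ now belongs to $A'$. For small $s$, conditions (C1)--(C3) hold at time $s$ with the constants $(K'/2,3\eta/2)$. Suppose the claim is false. By continuity and Proposition \ref{prop:local} there are then $s_j<t_j\to0$ such that the solution is $(K',2\eta)$-controlled on $[s_j,t_j]$, while one of the conditions with the constants $(K'/2,3\eta/2)$ fails at time $t_j$.

Let $\ell_j\to0$ with $\ell_j^2\ge t_j$. By Lemma \ref{lemma:gluing}(iii) and \eqref{eq:asymptotics}, the rescaled initial values $U_j$ are bounded by $o(1)+O(\eps_j^{k-1})$ in $L^2_\loc(\{r>0\})$. So \eqref{eq:outer} holds. By Lemma \ref{lemma:gluing}(ii) and \eqref{eq:asymptotics}, every limit satisfies $\Phi(s_\infty,\cdot)=P_\zeta(s_\infty,\cdot)$. By uniqueness,
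$$\Phi=P_\zeta\quad\text{for}\quad s_\infty\le t\le t_\infty .$$
In view of \eqref{eq:Lambda}, Lemma \ref{lemma:improve} applies, and neither (C1) nor (C2) fails. So (C3) fails at points $y_j$. If $y_j\to0$, the choice $\ell_j=d(t_j,y_j)$ shows that $\phi_j/(a(d)P_\zeta)\to1$ at $(t_j,y_j)$. If $y_j$ stays away from zero, the last assertion of Lemma \ref{lemma:improve} shows that this quotient is $Q(y_j)+o(1)$. As $|Q-1|\le\eta$, both cases give a contradiction.
\end{proof}

\section{Proof of the Theorem}

\subsection{Construction and regularity}
We choose one $t_+$ for all $\zeta\in\mathcal{Z}$. By Lemma \ref{lemma:structure}(a), a sequence of the solutions from Proposition \ref{prop:continuation} converges locally smoothly on $(0,t_+]\times\R^n$, as $s\to0$, to a solution $\m^\zeta$. It inherits (C1)--(C3) and the conclusions of Lemma \ref{lemma:structure}. We write $\phi^\zeta$ for its root.

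Outside any neighbourhood of $\Sigma$ the data $\m_s$ equal $\m_\ast$ for small $s$. There the solutions are bounded in every $H^\nu$ uniformly in $s$, and by the equation so are their time derivatives. Hence $\m^\zeta$ attains the values $\m_\ast$ at $t=0$ in every $H^\nu$ outside a neighbourhood of $\Sigma$, and $\m^\zeta\in C^0((0,t_+];H^\infty_\ast)$.

For $t\le0$ we let $\m^\zeta$ be the solution from Proposition \ref{prop:singular}. All spatial derivatives are continuous across $t=0$ outside $\Sigma$, and by the equation so are all time derivatives. After a shift in time we take $T=\delta^2$ and $T'=\delta^2+t_+$, and $\m_0$ is given by \eqref{eq:data}. We continue to use the unshifted time.

By (C1) and \eqref{eq:h} we have $\|\nabla\m^\zeta(t)\|_{L^\infty}\le c/h(|t|^{1/2})$. At $y=0$ and $r=|\phi|$, Lemma \ref{lemma:structure}(b) gives $|V|\to1$ as $t\to0$, and hence $|\nabla\m^\zeta|\ge r^{-1}|\del_\theta\m^\zeta|\ge c^{-1}/h(|t|^{1/2})$. By \eqref{eq:asymptotics} we have $h(\ell)=\ell^{2+o(1)}$. This proves (i).

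\subsection{Energy identities}
Let $2\le p<\frac52$, and choose $\vartheta>0$ with $(2+\vartheta)(p-2)<1$. Near $\Sigma$, condition (C1) gives for all $t$
$$|\nabla\m^\zeta|\le c\left(r+|y|^{2+\vartheta}\right)^{-1},$$
and the right side belongs to $L^p(Z_R)$. Dominated convergence, together with the continuity in $H^\nu$ away from $\Sigma$, shows that $\m^\zeta-\m_\infty$ is continuous in time with values in $W^{1,p}(\R^n)$.

The identities \eqref{eq:energy}, \eqref{eq:local} and \eqref{eq:div} hold classically for $t<0$ and for $t>0$. By the continuity in $H^1$, the identity \eqref{eq:energy} extends up to $t=0$ from both sides. In particular $\del_t\m^\zeta\in L^2$. For the same reason, the boundary terms at $t=0$ cancel when \eqref{eq:local} and \eqref{eq:div} are tested. Thus $\m^\zeta$ is a weak solution, and (ii) holds.

\subsection{The solutions are different}
Let $\zeta=e^{2\pi i\kappa/k}$ and $0<t\le t_+$. Since $P_\zeta(t,0)=(1+\zeta)\mu t$, condition (C3) gives
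$$\left|\frac{|\phi^\zeta(t,0)|}{2|\mu|\,t\,|a(\sqrt t)|}-\cos\frac{\pi\kappa}k\right|\le2\eta .$$
For $0\le\kappa<N\le k/2$ these cosines differ from each other by at least $1-\cos(\pi/k)\ge2/k^2>4\eta$. The number $|\phi^\zeta(t,0)|$ is determined by the map $\m^\zeta(t)$. So the $N$ maps are pairwise different.

Finally let $n=3$. An equivariant map sends the boundary of the half plane $\Pi=\{\theta=0\}$ and infinity to $\m_\infty$, so its restriction to $\Pi$ has a degree. Its Hopf invariant is $k$ times this degree, up to a sign fixed by orientation conventions, see \cite{Kundu-Rybakov}. The degree $\deg_\zeta$ of $\m^\zeta(t)|_\Pi$ is constant for $t\in(0,t_+]$, and we compute it as $t\searrow0$.

Fix a small $\ell>0$. Outside $Z_\ell$ both $\m^\zeta(t)$ and $\m^1(t)$ converge to $\m_\ast$ uniformly in $C^1$. So one can be deformed into the other outside $Z_{2\ell}$ by a $C^1$-small homotopy that is constant on $Z_\ell$. With the area form $\omega$ of $\St$, this gives
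$$4\pi(\deg_\zeta-\deg_1)=\int_{\Pi\cap Z_\ell}\left((\m^\zeta)^\ast\omega-(\m^1)^\ast\omega\right)+o(1).$$
On $\Pi\cap Z_\ell$ the pull-back of $\omega$ is the exterior derivative of the smooth form
$$\frac{2\Im(\bar g\,{\rm d}g)}{r^{2k}+|g|^2},$$
which equals $2k\,{\rm d}\arg\phi$ on the axis. By Stokes' theorem, and since the contributions of the other three sides cancel in the limit,
$$4\pi(\deg_\zeta-\deg_1)=\pm2k\left[\arg\frac{\phi^\zeta(t,y)}{\phi^1(t,y)}\right]_{y=-\ell}^{y=\ell}+o(1).$$
By (C3) and \eqref{eq:k} the quotient has positive real part for $|y|\le\ell$. As $t\searrow0$, its $k$-th power tends to $1$ at $y=\pm\ell$. By (C3) again, the quotient therefore tends to $1$ at $y=\ell$ and to $\zeta$ at $y=-\ell$. Hence $\deg_\zeta-\deg_1=\mp\kappa$, with the same sign for all $\kappa$, and the Hopf invariants are pairwise different. This proves (iii), and with it the Theorem. \qed

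\end{document}
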